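\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Dimension-free monogamy and the hardness of three-player entangled games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The simplest way to protect a two-player game against entanglement is to add a third player who must repeat the answer of one of the others. This is known to rule out perfect cheating. However, the known error bound deteriorates polynomially with the number of questions, and it has remained open whether a constant gap survives. In this paper, we show that it does. For every game, the error of three entangled players is at least one eleventh of the classical error, whatever the numbers of questions and answers and the dimension of the shared state. The proof contracts copies of the shared state along a binary tree to obtain one measurement that predicts the answers to all questions. As a consequence, the entangled value of three-player XOR games is NP-hard to approximate within any factor smaller than two. This factor is optimal, and an earlier proof of the statement was withdrawn in 2020. We also obtain a quantum de Finetti theorem for product observables whose error is independent of the dimension and has the optimal order of magnitude.
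\end{abstract}

\section{Introduction}

Let $G$ be a two-player game. A referee draws a pair of questions $(q,q')$, sends one to each player, and accepts or rejects their answers. Denote by $\val(G)$ the largest winning probability of classical players, and by $\val^*(G)$ the supremum for players who share a finite-dimensional entangled state. From $G$ one forms a three-player game $G^+$. The referee draws $(q,q')$ as before, duplicates one of the two questions by a fair coin, and hands the three questions to the players in random order. The players win if the duplicated question gets the same answer twice and the answers are accepted in $G$. We study the {\em extreme ratio between the entangled error and the classical error},
\begin{equation}\label{eq:ratio}
\phi:=\inf_{G:\,\val(G)<1}\frac{1-\val^*(G^+)}{1-\val(G)}.
\end{equation}

Any deterministic strategy for $G$ can be played in $G^+$, and so $\phi\le1$. A positive lower bound is a quantitative form of the monogamy of entanglement. It says that answers on which three parties usually agree are close to answers fixed in advance. Agreement between two parties has no such consequence, as the magic square game shows~\cite{CHTW04}.

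Adding a third player in this way was proposed by Kempe, Kobayashi, Matsumoto, Toner, and Vidick~\cite{KKMTV11} in 2008. They built a classical strategy by performing the measurements for all questions one after another. Each measurement disturbs the state, and their bound loses a polynomial in the number of questions. This gave NP-hardness of the entangled value within an inverse polynomial. They left open whether the loss can be removed and whether a constant gap is NP-hard.

Later work avoided the loss by using special algebraic tests. Ito and Vidick~\cite{IV12} analysed the multilinearity test and proved $\mathrm{NEXP}\subseteq\mathrm{MIP}^*$. Vidick~\cite{V16} used a low-degree test to argue that three-player XOR games are NP-hard to approximate within $2-\eps$. An error in the analysis of that test invalidated the proofs of these hardness results~\cite{V20}. A weaker test~\cite{JNVWY20b} suffices for $\mathrm{MIP}^*=\mathrm{RE}$~\cite{JNVWY20a}, but the resulting games have tables of superpolynomial size. We refer to Natarajan and Nirkhe~\cite{NN24} for an account of what was lost, and to Cleve, Culf, and Taller~\cite{CCT26} for recent hardness results on games with binary answers. To our knowledge, neither $\phi>0$ nor the statement of~\cite{V16} has been established.

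A related line of work concerns states on $(\C^n)^{\otimes d}$ that are invariant under permutations of the $d$ parties. Their two-party marginals are within $O(n^2/d)$ of separable states in trace norm~\cite{CKMR07}. The error drops to $O(\sqrt{\log n/d})$ under local measurements~\cite{BCY11,BH17}. Both estimates depend on $n$, over which the referee of a game has no control.

Our construction resembles the unfolded identity tensors of Cao, He, Li, and Wang~\cite[Section 3.2]{CHLW23}. Evaluating such a tensor means joining the modes of several tensors in pairs and summing, and they bound this contraction with no factor depending on the dimensions. We contract many copies of the state of the players, joined along a binary tree. The estimate needed on a tree is the second moment computation of Kesten and Stigum~\cite{KS66}, familiar from broadcasting on trees~\cite{EKPS00}. The dimension enters only at the leaves, and its contribution vanishes as the tree grows. Each level of the tree is a pretty good measurement~\cite{HW94}, and the passage from many copies to a measurement is in the spirit of~\cite{BA06}.

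\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Problem & Earlier result & This paper & Reference\\\hline
Loss from $G$ to $G^+$ & polynomial in questions~\cite{KKMTV11} & factor $11$ & Thm.~\ref{thm:main}\\
Three-player XOR games, $2-\eps$ & proof withdrawn~\cite{V16,V20} & NP-hard & Thm.~\ref{thm:xor}\\
de Finetti, product observables & $O(\sqrt{\log n/d})$~\cite{BCY11} & $\Theta(1/d)$ & Thm.~\ref{thm:definetti}\\\hline
\end{tabular}
\caption{Earlier and new results.}\label{table:list}
\end{table}

Table~\ref{table:list} compares our results with the literature. Our contributions are the following.
\begin{enumerate}
\item We prove that $\phi\ge\frac1{11}$, by constructing one measurement that predicts the answers to all questions.
\item We determine the threshold for NP-hardness of approximating the entangled value of three-player XOR games.
\item We prove a dimension-free de Finetti theorem, and show by an unfolded identity tensor that its rate is optimal.
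\item We obtain a polynomial-time additive approximation of the spectral norm of tensors with bounded symmetric slices.
\end{enumerate}

Section~\ref{sec:prep} collects notation and basic facts. The bound on $\phi$ is proved in Section~\ref{sec:main}. XOR games, the de Finetti theorem and the spectral norm are treated in Section~\ref{sec:other}.

\section{Preparation}\label{sec:prep}

All sets of questions, answers and outcomes are finite, and all Hilbert spaces are finite-dimensional. The real space of $n\times n$ Hermitian matrices is denoted by $\HH^n$, and $\preceq$ is the semidefinite order. An operator of one player is identified with its tensor product with identities when no confusion can arise.

\subsection{Games and strategies}

A {\em measurement} is a family $(E_\omega)$ of positive semidefinite matrices summing to $I$. An entangled strategy of three players consists of a unit tensor $\psi\in\C^{n_1}\otimes\C^{n_2}\otimes\C^{n_3}$ and a measurement $(P^{j,q}_a)_a$ on $\C^{n_j}$ for each player $j$ and question $q$. The questions $(q_1,q_2,q_3)$ receive the answers $(a_1,a_2,a_3)$ with probability
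$$
\langle\psi,(P^{1,q_1}_{a_1}\otimes P^{2,q_2}_{a_2}\otimes P^{3,q_3}_{a_3})\psi\rangle.
$$
In a two-player game we take the two question sets to be disjoint. A deterministic strategy is then one function from questions to answers, which we call a {\em table}.

\subsection{Symmetric tensor and symmetric strategy}

A strategy is {\em symmetric} if $\psi$ is a symmetric tensor and all players use the same measurements $(P^q_a)_a$. The following reduction is from~\cite{KKMTV11}. In tensor language it is the symmetric embedding of~\cite{RV13} and~\cite[Section 2.2]{CHLW23}.

\begin{lemma}\label{thm:sym}
For any strategy of three players with common question and answer sets, there is a symmetric strategy that assigns the three original roles by a uniformly random permutation and then follows the original strategy.
\end{lemma}
\begin{proof}
Let $\C^n=\C^{n_1}\oplus\C^{n_2}\oplus\C^{n_3}$. The six mode transposes of $\psi$ lie in six different blocks of $(\C^n)^{\otimes3}$. Take their sum divided by $\sqrt6$, and let $P^q_a=P^{1,q}_a\oplus P^{2,q}_a\oplus P^{3,q}_a$. These matrices are block diagonal, so there are no cross terms between transposes. The role of a player is found by projecting onto the three summands, which commutes with every $P^q_a$.
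\end{proof}

\subsection{Basic properties of contractions}

Let $\rho$ be a permutation-invariant density matrix on $(\C^n)^{\otimes3}$, with two-party marginal $\rho_2$ and one-party marginal $D$. The {\em disagreement} of $X\in\HH^n$ is
\begin{equation}\label{eq:delta}
\Delta(X):=\tfrac12\tr\big(\rho_2(X\otimes I-I\otimes X)^2\big)=\tr(DX^2)-\tr\big(\rho_2(X\otimes X)\big).
\end{equation}
Suppose that $D$ is invertible. We equip $\HH^n$ with the inner product $\langle X,Y\rangle_D:=\tr(D^{1/2}XD^{1/2}Y)$. The Cauchy--Schwarz inequality for two copies of $D^{1/2}X$ gives
\begin{equation}\label{eq:cs}
\|X\|_D^2\le\tr(DX^2).
\end{equation}
For Hermitian $Z$ on $\C^n\otimes\C^n$ and for $Y\in\HH^n$, define
$$
\Lambda(Z):=D^{-1/2}\tr_{23}\big(\rho(I\otimes Z)\big)D^{-1/2}
\quad\mbox{and}\quad
\Phi Y:=\Lambda(Y\otimes I)=\Lambda(I\otimes Y),
$$
where $\tr_{23}$ is the partial trace over the last two parties.

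\begin{lemma}\label{thm:basic}
The map $\Lambda$ preserves positive semidefiniteness, and satisfies $\Lambda(I)=I$ and $\tr(D\Lambda(Z))=\tr(\rho_2Z)$. The map $\Phi$ satisfies
\begin{equation}\label{eq:kernel}
\langle X,\Phi Y\rangle_D=\tr\big(\rho_2(X\otimes Y)\big).
\end{equation}
It is self-adjoint for $\langle\cdot,\cdot\rangle_D$, and its eigenvalues lie in $[-1,1]$.
\end{lemma}
\begin{proof}
If $Z\succeq O$, the partial trace equals $\tr_{23}\big((I\otimes Z^{1/2})\rho(I\otimes Z^{1/2})\big)\succeq O$. For $Z=I$ it equals $D$. By definition $\langle X,\Lambda(Z)\rangle_D=\tr(\rho(X\otimes Z))$. Taking $X=I$ gives the trace identity, and taking $Z=Y\otimes I$ gives~\eqref{eq:kernel}, whose right hand side is symmetric in $X$ and $Y$. Finally, $-I\preceq Y\preceq I$ implies $-I\preceq\Phi Y\preceq I$, which bounds the eigenvalues.
\end{proof}

\section{Extreme ratio between entangled and classical errors}\label{sec:main}

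The central theorem of the paper is the following.

\begin{theorem}\label{thm:main}
Consider any finite sets of questions and answers.
\begin{enumerate}
\item Given a symmetric three-player strategy, let $\delta_q$ be the probability that two players who are both asked $q$ answer differently. For every $\eta>0$ the third player has one measurement, whose outcome is a table $\theta$, such that for every $q$,
\begin{equation}\label{eq:predict}
\Pr[\mbox{the answer of the first player to $q$ differs from $\theta(q)$}]\le5\delta_q+\eta.
\end{equation}
\item Every two-player game $G$ satisfies
$$
\tfrac1{11}\big(1-\val(G)\big)\le1-\val^*(G^+)\le1-\val(G).
$$
In particular, $\phi\ge\frac1{11}$.
\end{enumerate}
\end{theorem}

We construct the measurement in Section~\ref{sec:tree}, bound its prediction error in Section~\ref{sec:variance}, and turn its outcomes into tables in Section~\ref{sec:round}.

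\subsection{Contraction along a binary tree}\label{sec:tree}

Assume that $D$ is invertible. Let $U_1,U_2,\dots,U_{n^2}$ be an orthonormal basis of $\HH^n$ with $\Phi U_i=\lambda_iU_i$, and let
$$
\mathbb U:=\operatorname{span}\{U_i:\lambda_i>1/\sqrt2\}.
$$
This space contains $I$, and $\Phi$ is invertible on it. Negative powers of $\Phi$ will always refer to this restriction.

\begin{definition}
Given a measurement $(E_\omega)$, a real function $f$ on its outcomes represents $X\in\HH^n$ if $\sum_\omega f(\omega)E_\omega=X$. The cost of $f$ is $\sum_\omega f(\omega)^2\tr(DE_\omega)$.
\end{definition}

We look for one measurement that represents all matrices in $\mathbb U$ at low cost. Start from any measurement $E^0$ whose elements span $\HH^n$. For instance, scale a spanning set of positive semidefinite matrices so that its sum is at most $I$, and add the remainder. Define recursively
\begin{equation}\label{eq:tree}
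E^{t+1}_{(\omega,\omega')}:=\Lambda\big(E^t_\omega\otimes E^t_{\omega'}\big).
\end{equation}
Every $E^t$ is a measurement by Lemma~\ref{thm:basic}.

To see the tree, consider the real symmetric tensor with entries $\tr(\rho(U_i\otimes U_j\otimes U_k))$, whose mode-$1$ matricization is $\Lambda$. An element of $E^t$ is a contraction of $2^t-1$ copies of this tensor with $2^t$ elements of $E^0$ at the leaves. Every summed index appears in exactly two factors, as in the contractions of~\cite{CHLW23}.

\begin{proposition}\label{thm:cost}
There is a constant $K$, depending on $\rho$ and $E^0$ but not on $t$, such that every $Z=\sum_iz_iU_i\in\mathbb U$ is represented in $E^t$ at cost at most
\begin{equation}\label{eq:cost}
\sum_{\lambda_i>1/\sqrt2}\left(\frac{\lambda_i}{2\lambda_i^2-1}+\frac{K}{(2\lambda_i^2)^t}\right)z_i^2.
\end{equation}
\end{proposition}
\begin{proof}
The linear map $f\mapsto\sum_\omega f(\omega)E^0_\omega$ is onto $\HH^n$. A linear right inverse provides representing functions of cost $c_0(Z)\le K\|Z\|_D^2$ for some $K$.

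Suppose that representing functions have been chosen in $E^t$, with costs $c_t(\cdot)$. Given $Z\in\mathbb U$, let $Y=\Phi^{-1}Z\in\mathbb U$ and let $f$ be the function chosen for $Y$. Set
$$
f'(\omega,\omega')=\tfrac12\big(f(\omega)+f(\omega')\big).
$$
By~\eqref{eq:tree}, $f'$ represents $\frac12\Lambda(Y\otimes I+I\otimes Y)=\Phi Y=Z$ in $E^{t+1}$. By Lemma~\ref{thm:basic}, its cost is
\begin{align*}
c_{t+1}(Z)&=\frac14\sum_{\omega,\omega'}\big(f(\omega)+f(\omega')\big)^2\tr\big(\rho_2(E^t_\omega\otimes E^t_{\omega'})\big)\\
&=\frac12c_t(Y)+\frac12\tr\big(\rho_2(Y\otimes Y)\big)
=\frac12c_t(\Phi^{-1}Z)+\frac12\langle Z,\Phi^{-1}Z\rangle_D.
\end{align*}
Iterating this identity gives
$$
c_t(Z)=2^{-t}c_0(\Phi^{-t}Z)+\sum_{j=1}^t2^{-j}\langle Z,\Phi^{1-2j}Z\rangle_D.
$$
The bound~\eqref{eq:cost} follows since $\sum_{j\ge1}2^{-j}\lambda^{1-2j}=\frac{\lambda}{2\lambda^2-1}$ for $\lambda>1/\sqrt2$.
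\end{proof}

The third player is responsible for the factor $\frac12$ in front of $c_t$, because each node of the tree has two children. This factor makes the dimension-dependent term in~\eqref{eq:cost} tend to zero.

\subsection{Conditional variance}\label{sec:variance}

Suppose that the third party performs a measurement $E$. Let $p_\omega=\tr(DE_\omega)$ be the probability of the outcome $\omega$, and let $\sigma_\omega$ be the resulting state of the first party. Thus $p_\omega\tr(\sigma_\omega X)=\tr(\rho_2(X\otimes E_\omega))$. The mean conditional variance of $X\in\HH^n$ is
\begin{equation}\label{eq:var}
V_E(X):=\sum_\omega p_\omega\big(\tr(\sigma_\omega X^2)-(\tr(\sigma_\omega X))^2\big)=\tr(DX^2)-\sum_\omega p_\omega(\tr(\sigma_\omega X))^2.
\end{equation}

\begin{proposition}\label{thm:variance}
For every permutation-invariant density matrix $\rho$ on $(\C^n)^{\otimes3}$ and every $\eta>0$, there is a measurement $E$ such that
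$$
V_E(X)\le5\Delta(X)+\eta\tr(DX^2)\quad\mbox{for all }X\in\HH^n.
$$
\end{proposition}
\begin{proof}
First let $D$ be invertible, and take $E=E^t$ with $t$ so large that $K(2\lambda_i^2)^{-t}\le\eta$ whenever $\lambda_i>1/\sqrt2$. Given $X=\sum_ix_iU_i$, let
$$
Z=\sum_{\lambda_i>1/\sqrt2}(2\lambda_i^2-1)x_iU_i,
$$
and let $f$ represent $Z$ as in Proposition~\ref{thm:cost}. A variance is at most the mean square deviation from any constant. Using~\eqref{eq:kernel}, \eqref{eq:cost} and $0<2\lambda_i^2-1\le1$, we obtain
\begin{align*}
V_E(X)&\le\sum_\omega p_\omega\tr\big(\sigma_\omega(X-f(\omega)I)^2\big)
=\tr(DX^2)-2\langle X,\Phi Z\rangle_D+\sum_\omega p_\omega f(\omega)^2\\
&\le\tr(DX^2)-\sum_{\lambda_i>1/\sqrt2}\lambda_i(2\lambda_i^2-1)x_i^2+\eta\|X\|_D^2.
\end{align*}
If $1/\sqrt2<\lambda\le1$, then
$$
1-\lambda(2\lambda^2-1)=(1-\lambda)(1+2\lambda+2\lambda^2)\le5(1-\lambda).
$$
If $\lambda\le1/\sqrt2$, then $1\le5(1-\lambda)$. With $e=\tr(DX^2)-\|X\|_D^2$, it follows that
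$$
V_E(X)\le e+5\sum_i(1-\lambda_i)x_i^2+\eta\|X\|_D^2.
$$
On the other hand, $\Delta(X)=e+\sum_i(1-\lambda_i)x_i^2$ by~\eqref{eq:delta} and~\eqref{eq:kernel}. As $e\ge0$ by~\eqref{eq:cs}, the claim follows.

In general, let $P$ project onto the range of $D$. The state $\rho$ is supported on the third tensor power of this range. Apply the above there and add $I-P$ to the measurement. Passing from $PXP$ to $X$ increases the three quantities $V_E$, $\Delta$ and $\tr(DX^2)$ by the same amount $\tr(DX(I-P)X)\ge0$, which preserves the inequality.
\end{proof}

\subsection{Rounding to a classical strategy}\label{sec:round}

Take a symmetric strategy, let $\rho=\psi\psi^*$, and let $E$ be given by Proposition~\ref{thm:variance}. On the outcome $\omega$, the third player outputs the table $\theta$ in which $\theta(q)$ is an answer $a$ maximizing $\tr(\sigma_\omega P^q_a)$. The largest entry of a probability vector is at least the sum of the squares of its entries. By~\eqref{eq:var} and~\eqref{eq:delta}, the first player therefore answers $q$ by $\theta(q)$ with probability at least
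\begin{align*}
\sum_a\sum_\omega p_\omega(\tr(\sigma_\omega P^q_a))^2
&\ge5\sum_a\tr\big(\rho_2(P^q_a\otimes P^q_a)\big)-(4+\eta)\sum_a\tr\big(D(P^q_a)^2\big)\\
&\ge5(1-\delta_q)-(4+\eta),
\end{align*}
where the last step uses $\sum_a(P^q_a)^2\preceq I$. This is~\eqref{eq:predict}. By symmetry it holds for the second player as well.

Now consider a strategy that loses $G^+$ with probability $\eps$. The referee treats the three players alike, so by Lemma~\ref{thm:sym} we may assume that the strategy is symmetric. Each of the two checks fails with probability at most $\eps$. Hence the first two players lose $G$ with probability at most $\eps$, and $\frac12\E(\delta_q+\delta_{q'})\le\eps$.

Let the first two players play $G$ while the third produces $\theta$. The table is independent of $(q,q')$. It can lose $G$ only if the two players lose or one of them deviates from it. The union bound gives
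$$
1-\val(G)\le\Pr[\theta\mbox{ loses}]\le\eps+5\,\E(\delta_q+\delta_{q'})+2\eta\le11\eps+2\eta.
$$
Letting $\eta\to0$ proves the lower bound in the second part. For the upper bound, all three players follow an optimal table. The proof of Theorem~\ref{thm:main} is complete.

The argument uses nothing about the game. If a classical theorem decodes the tables that pass some test into polynomials or satisfying assignments, then it applies to $\theta$, and~\eqref{eq:predict} transfers its conclusion to three entangled players.

\section{Related problems}\label{sec:other}

We now apply Theorem~\ref{thm:main} and Proposition~\ref{thm:variance} to three further problems.

\subsection{Three-player XOR games}

In an {\em XOR game} the referee draws three questions and a sign $\tau$. Each player answers $\pm1$, and they win if the product of the answers is $\tau$. The game is given by an explicit list of rational probabilities. Random answers win with probability $\frac12$, so approximation within a factor of two is trivial.

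\begin{theorem}\label{thm:xor}
For every $0<\eps<\frac14$, it is NP-hard under deterministic polynomial-time reductions to distinguish three-player XOR games with $\val(G)\ge1-\eps$ from those with $\val^*(G)\le\frac12+\eps$.
\end{theorem}

The plan is that of H{\aa}stad~\cite{H01}, which was also followed in~\cite{V16}. We obtain a constant gap, amplify it, and apply a long code test. The only external result used is the PCP theorem~\cite{AS98,ALMSS98} in the following form.

\begin{theorem}\label{thm:pcp}
There is $\gamma>0$ such that, for 3-CNF formulas with three distinct variables in every clause, it is NP-hard to distinguish satisfiable formulas from those in which every assignment violates at least a fraction $\gamma$ of the clauses.
\end{theorem}

Call formulas of the second kind {\em far}. Given a formula $F$, let $\nu$ be the distribution of a uniform variable in a uniform clause. In the game $G_F$, the first player gets $x\sim\nu$ and returns a bit. Each of the other two independently gets a uniform clause containing $x$, and returns one of its seven satisfying assignments. They win if the three values given to $x$ are equal.

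\begin{lemma}\label{thm:base}
If $F$ is far, then $\val^*(G_F)\le1-\frac{\gamma}{45}$.
\end{lemma}
\begin{proof}
Suppose that a strategy loses with probability $\delta$. The second and third players can answer a variable $x$ by privately drawing a clause $c$ containing it, measuring, and reporting the value of $x$. All three players now answer variables. Symmetrizing by Lemma~\ref{thm:sym} gives a strategy with $\E_{x\sim\nu}\delta_x\le\delta$.

By~\eqref{eq:predict}, the first player deviates from the assignment $\theta$ with probability at most $5\delta+\eta$. With probability $\frac13$ this player holds the second role. Conditioned on that event, the probability of a deviation is at most $15\delta+3\eta$. In the conditioned experiment, $c$ is uniform and independent of $\theta$. Given $c$, the variable $x$ is uniform in $c$ and independent of $\theta$ and of the measured assignment to $c$. That assignment satisfies $c$, and it differs from $\theta$ somewhere on $c$ with probability at most $45\delta+9\eta$. Hence $\gamma\le45\delta+9\eta$ for all $\eta>0$.
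\end{proof}

To amplify the gap we hide questions among dummy ones, an idea of Feige and Kilian~\cite{FK00} that was applied to entangled players in~\cite{KV11}. Fix integers $r<R$, and let $u=(x_1,\dots,x_r)$ consist of independent samples from $\nu$. Given $u$, form a list $v$ of $R$ clauses as follows. Choose distinct positions $j_1,\dots,j_r$ uniformly, put a uniform clause containing $x_i$ at position $j_i$, and fill the other positions with independent uniform clauses.

Let $L_u=\{0,1\}^r$, and let $L_v$ consist of the $7^R$ lists of satisfying assignments to the individual clauses of $v$. The map $\pi:L_v\to L_u$ reads the value of each $x_i$ at position $j_i$. In the game $G_F^{r,R}$, the referee draws $u$ and then two independent samples $(v,\pi)$ and $(v',\pi')$. The players receive $u,v,v'$ and return labels $a\in L_u$, $b\in L_v$, $b'\in L_{v'}$. They win if $a=\pi(b)=\pi'(b')$.

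\begin{lemma}\label{thm:amplify}
For every $\zeta>0$ there are $r$ and $R$ such that $\val^*(G_F^{r,R})\le\zeta$ for every far formula $F$.
\end{lemma}
\begin{proof}
Fix a strategy with state $\psi$. For a list $w$ of $k\le r$ variables, we define measurements $A^w,B^w,C^w$ of the three players with outcomes in $\{0,1\}^k$. The first player plants the entries of $w$ at random distinct positions of a list of length $r$, fills the rest from $\nu$, measures, and reports the bits at those positions. Each of the others draws a clause containing each variable of $w$, plants these in the same way in a list of $R$ otherwise uniform clauses, measures, and reports the values of the variables. For $w\sim\nu^k$, let
$$
p_k=\E_w\sum_{a\in\{0,1\}^k}\langle\psi,(A^w_a\otimes B^w_a\otimes C^w_a)\psi\rangle.
$$
Then $p_0=1$. Moreover, $p_r$ is the winning probability, because $B^u_a$ and $C^u_a$ are unchanged when $u$ and $a$ are reordered together.

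We first show that one more planted question has little effect. For $k<r$, let $B^{w,c}_{a,z}$ be defined like $B^w_a$, except that the clause $c$ is planted at a further random position and its assignment $z$ is also reported. Put $B^{w,c}_a=\sum_zB^{w,c}_{a,z}$. For a uniform clause $c$ and any vector $\xi$, we claim that
\begin{equation}\label{eq:bessel}
\E_c\|(B^{w,c}_a-B^w_a)\xi\|^2\le\frac{\|\xi\|^2}{R-k}.
\end{equation}
Indeed, fix the positions and clauses used for $w$. The operator $M$ for reporting $a$ satisfies $O\preceq M\preceq I$ and is a function of $R-k$ independent clauses $c_j$. The random vectors $(\E[M\mid c_j]-\E M)\xi$ are the projections of $M\xi$ onto mutually orthogonal subspaces of $L^2$. Their mean squared norms therefore sum to at most $\|\xi\|^2$. Averaging over $j$ and the fixed data gives~\eqref{eq:bessel} by convexity.

The estimate passes to square roots. Write $S=B^{w,c}_a$ and $T=B^w_a$. Since $S^j-T^j=\sum_{i=0}^{j-1}S^i(S-T)T^{j-1-i}$ and $T$ does not depend on $c$, we get from~\eqref{eq:bessel} that
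\begin{equation}\label{eq:root}
\E_c\|(\sqrt S-\sqrt T)\psi\|\le\kappa(R-k),\quad
\kappa(m):=\inf_h\Big(2\max_{0\le y\le1}|\sqrt y-h(y)|+\frac1{\sqrt m}\sum_jj|h_j|\Big),
\end{equation}
where $h(y)=\sum_jh_jy^j$ runs over real polynomials. The function $\kappa$ is nonincreasing and tends to zero by the Weierstrass theorem. The same estimates hold for $C^{w,c}_a$. They also hold for $A^{w,x}_a=\sum_bA^{(w,x)}_{(a,b)}$, with $x\sim\nu$ and $r$ in place of $R$.

Next we compare $p_{k+1}$ with $p_k$. Fix $w$ and $a$. There are measurements $(Q^c_z)_z$ with
$$
B^{w,c}_{a,z}=\sqrt{B^{w,c}_a}\,Q^c_z\sqrt{B^{w,c}_a},
$$
obtained by inverting $B^{w,c}_a$ on its range and assigning its kernel to any outcome. Do the same for the other players. These are measurements for $G_F$. Let $W$, with $O\preceq W\preceq I$, be their winning operator on the questions $(x,c,c')$, and put
$$
\xi=\Big(\sqrt{A^w_a}\otimes\sqrt{B^w_a}\otimes\sqrt{C^w_a}\Big)\psi,\qquad
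\xi'=\Big(\sqrt{A^{w,x}_a}\otimes\sqrt{B^{w,c}_a}\otimes\sqrt{C^{w,c'}_a}\Big)\psi.
$$
We have $p_k=\E_w\sum_a\|\xi\|^2$ and $p_{k+1}=\E_w\sum_a\E_{x,c,c'}\langle\xi',W\xi'\rangle$. By~\eqref{eq:root}, $\E_{x,c,c'}\|\xi'-\xi\|\le3\kappa(r-k)$. As $\xi$ does not depend on $(x,c,c')$, we also have $\E_{x,c,c'}\langle\xi,W\xi\rangle\le\val^*(G_F)\|\xi\|^2$. Therefore
$$
p_{k+1}\le\val^*(G_F)\,p_k+6\cdot2^k\kappa(r-k).
$$
By Lemma~\ref{thm:base}, every $s<r$ satisfies $p_s\le(1-\frac\gamma{45})^s+6\cdot2^s\kappa(r-s)$.

Finally we compare $p_r$ with $p_s$. Let $w$ be the first $s$ entries of $u$. For $a\in\{0,1\}^s$, let the subscript $a*$ denote the sum over all outcomes beginning with $a$. Then
$$
p_r\le\E_u\sum_a\langle\psi,(A^u_{a*}\otimes B^u_{a*}\otimes C^u_{a*})\psi\rangle.
$$
Removing the last $r-s$ variables one at a time, \eqref{eq:bessel} and convexity give
$$
\E_u\sum_a\|(B^u_{a*}-B^w_a)\psi\|\le\sum_{k=s}^{r-1}\frac{2^k}{\sqrt{R-k}}\le\frac{2^r}{\sqrt{R-r}},
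$$
and likewise for $C$. After these two replacements, only $A^u_{a*}$ depends on the last $r-s$ variables, and its average over them is $A^w_a$. Hence
$$
p_r\le\Big(1-\frac\gamma{45}\Big)^s+6\cdot2^s\kappa(r-s)+\frac{2^{r+1}}{\sqrt{R-r}}.
$$
Choosing $s$, then $r$, and then $R$ makes each term at most $\zeta/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xor}]
Choose $\zeta>0$ with $3(\zeta/(4\eps^2))^{1/4}\le2\eps$, and take $r,R$ from Lemma~\ref{thm:amplify}. The referee draws $u$ and $(v,\pi)$, uniform functions $f:L_u\to\{\pm1\}$ and $g:L_v\to\{\pm1\}$, and a uniform sign $\tau$. The referee also draws $\mu:L_v\to\{\pm1\}$, whose values are independently $-1$ with probability $\eps$, and sets $h=\tau\cdot g\cdot(f\circ\pi)\cdot\mu$. The questions are $(u,f)$, $(v,g)$ and $(v,h)$, and the target sign is $\tau$. Since $r$ and $R$ are constants, this game can be listed in polynomial time, where we may take $\eps$ to be rational.

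If $F$ is satisfiable, a satisfying assignment determines labels $a\in L_u$ and $b\in L_v$ with $\pi(b)=a$. The answers $f(a),g(b),h(b)$ have product $\tau\mu(b)$, so they win with probability $1-\eps$.

Now let $F$ be far, and take an entangled strategy that wins with probability $\frac12(1+\varrho)$. For each question, form the difference of the two measurement operators. Expand these as functions of $f,g,h$ in the characters, such as $f\mapsto\prod_{a\in\alpha}f(a)$. This gives Hermitian coefficients $\hat A^u_\alpha$, $\hat B^v_\beta$, $\hat C^v_\beta$ for $\alpha\subseteq L_u$ and $\beta\subseteq L_v$. By Parseval's identity, the squares in each family sum to at most $I$.

Let $\pi_2(\beta)$ be the set of labels with an odd number of preimages in $\beta$. Its size has the parity of $|\beta|$. Fix $u$ and a set $\alpha$ of odd size. Averaging over $(v,\pi)$ given $u$, define
$$
K_\alpha=\E\!\!\sum_{\pi_2(\beta)=\alpha}\!\!(1-2\eps)^{|\beta|}\hat B^v_\beta\otimes\hat C^v_\beta,\qquad
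S_\alpha=\E\!\!\sum_{\pi_2(\beta)=\alpha}\!\!(1-2\eps)^{|\beta|}(\hat B^v_\beta)^2,
$$
and define $T_\alpha$ like $S_\alpha$ with $\hat C$ in place of $\hat B$. Then $\sum_\alpha S_\alpha\preceq I$ and $\sum_\alpha T_\alpha\preceq I$. Orthogonality of characters gives
$$
\varrho=\E_u\sum_{|\alpha|\text{ odd}}\langle\xi_\alpha,K_\alpha\psi\rangle,\quad\mbox{where }\xi_\alpha=\hat A^u_\alpha\psi.
$$
For any vector $\xi$, the Cauchy--Schwarz inequality shows that
\begin{equation}\label{eq:two}
|\langle\xi,K_\alpha\psi\rangle|\le\min\big\{\|S_\alpha^{1/2}\xi\|\,\|T_\alpha^{1/2}\psi\|,\ \|T_\alpha^{1/2}\xi\|\,\|S_\alpha^{1/2}\psi\|\big\}.
\end{equation}

The operators $S_\alpha$ and $T_\alpha$ belong to different players and so commute. Given $y>0$, use their spectral projections to split $\xi_\alpha$ into three parts: one where $S_\alpha<y$, one where $S_\alpha\ge y>T_\alpha$, and one where both are at least $y$. Applying~\eqref{eq:two} to each part,
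$$
|\langle\xi_\alpha,K_\alpha\psi\rangle|\le\sqrt y\,\|\xi_\alpha\|\big(\|T_\alpha^{1/2}\psi\|+\|S_\alpha^{1/2}\psi\|\big)+\frac1{\sqrt y}\|S_\alpha^{1/2}T_\alpha^{1/2}\xi_\alpha\|\,\|T_\alpha^{1/2}\psi\|.
$$
Summing over $\alpha$, averaging over $u$ and using Cauchy--Schwarz again, we obtain
\begin{equation}\label{eq:bias}
\varrho\le2\sqrt y+\sqrt{P/y},\quad\mbox{where }P=\E_u\sum_{|\alpha|\text{ odd}}\langle\psi,((\hat A^u_\alpha)^2\otimes S_\alpha\otimes T_\alpha)\psi\rangle.
\end{equation}

To bound $P$, we play $G_F^{r,R}$ with the same state. The first player measures $\alpha$ with the operators $(\hat A^u_\alpha)^2$ and returns its least element in a fixed order. Each of the others measures a set $\beta$ in the same way and returns a uniform element of it. On the empty set and on the remaining outcome they answer arbitrarily. If $\pi_2(\beta)=\alpha$ has odd size, a uniform element of $\beta$ projects to the least element of $\alpha$ with probability at least $1/|\beta|\ge2\eps(1-2\eps)^{|\beta|}$. Since $(v,\pi)$ and $(v',\pi')$ are independent given $u$, this strategy wins with probability at least $4\eps^2P$.

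Thus $P\le\zeta/(4\eps^2)$ by Lemma~\ref{thm:amplify}. Taking $y=(\zeta/(4\eps^2))^{1/2}$ in~\eqref{eq:bias} gives $\varrho\le2\eps$, and the result follows from Theorem~\ref{thm:pcp}.
\end{proof}

One may require $\tau$ to be a function of the questions. To achieve this, cancel opposite signs on equal question triples and renormalize. This divides $\varrho$ by the remaining probability mass, which is at least $1-2\eps$ when $F$ is satisfiable. When the mass is smaller, the reduction outputs a fixed game of value close to $\frac12$, such as an inner product game. The theorem then follows after adjusting $\eps$.

\subsection{Many parties}

Grouping parties into three blocks turns Proposition~\ref{thm:variance} into a de Finetti theorem.

\begin{theorem}\label{thm:definetti}
Let $d\ge3$, and let $\rho_2$ be the two-party marginal of a permutation-invariant density matrix on $(\C^n)^{\otimes d}$. There is a mixture $\sigma=\sum_\omega p_\omega\sigma_\omega\otimes\sigma_\omega$ of product states such that
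$$
\big|\tr\big((\rho_2-\sigma)(X\otimes Y)\big)\big|\le\frac{10}{\lfloor d/3\rfloor}
$$
for all $X,Y\in\HH^n$ of operator norm at most one. For even $d$, no bound smaller than $\frac1{d-1}$ holds for all $n$.
\end{theorem}
\begin{proof}
Form three blocks of $m=\lfloor d/3\rfloor$ parties and discard the rest. Let $\bar X$ be the average of the $m$ copies of $X$ in a block. By~\eqref{eq:delta}, its disagreement for the three-block state is
$$
\Delta(\bar X)=\frac1m\Big(\tr(DX^2)-\tr\big(\rho_2(X\otimes X)\big)\Big)\le\frac2m,
$$
where $D$ is the marginal of one party. Measure the third block as in Proposition~\ref{thm:variance}. Given the outcome $\omega$, the other $2m$ parties remain in a permutation-invariant state. Let $\sigma_\omega$ be its one-party marginal.

The quantity $\tr((\rho_2-\sigma)(X\otimes Y))$ is the mean conditional covariance of $\bar X$ on the first block and $\bar Y$ on the second. Its absolute value is at most
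$$
\sqrt{V_E(\bar X)V_E(\bar Y)}\le\frac{10}m+\eta.
$$
The set of mixtures $\sigma$ is compact, so we may let $\eta\to0$.

For the lower bound, let $n=2^k$. Take the normalized unfolded identity tensor $(I_n/\sqrt n)^{\otimes d/2}$, and average its density matrix over all permutations of the parties. Two given parties are joined by an identity matrix with probability $\frac1{d-1}$, and are otherwise in the state $I/n^2$. Let $X_1,\dots,X_k$ be pairwise anticommuting real symmetric matrices of trace zero with $X_i^2=I$, for instance those of Jordan and Wigner. Then $\tr(\rho_2(X_i\otimes X_i))=\frac1{d-1}$ for every $i$.

Since $(\sum_ia_iX_i)^2=(\sum_ia_i^2)I$, every one-party state $\sigma'$ satisfies $\sum_i(\tr(\sigma'X_i))^2\le1$. Hence $\sum_i\tr(\sigma(X_i\otimes X_i))\le1$ for every separable $\sigma$. The error is thus at least $\frac1{d-1}-\frac1k$ for some $i$, and $k$ is arbitrary.
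\end{proof}

\subsection{Tensor spectral norm}

We close with an application to the spectral norm $\|\TT\|_\sigma$, the largest inner product of $\TT$ with a rank-one tensor of unit Frobenius norm. Let $\TT\in\R^{n\times n\times m}$ have symmetric mode-$3$ slices $X_1,\dots,X_m$ of operator norm at most one. On $(\R^n)^{\otimes d}$ define
$$
H_d=\frac1{md(d-1)}\sum_{i=1}^m\sum_{j\ne k}X_i^{(j)}X_i^{(k)},
$$
where $X^{(j)}$ acts on the $j$th factor.

\begin{corollary}
For every $d\ge3$,
$$
\frac{\|\TT\|_\sigma^2}m\le\lambda_{\max}(H_d)\le\frac{\|\TT\|_\sigma^2}m+\frac{10}{\lfloor d/3\rfloor}.
$$
Thus $\|\TT\|_\sigma^2/m$ can be computed to any fixed additive accuracy in deterministic polynomial time.
\end{corollary}
\begin{proof}
The spectral norm is the largest operator norm of $\sum_ia_iX_i$ over real unit vectors $a$. So $\|\TT\|_\sigma^2$ is the maximum of $\sum_i(\tr(\sigma'X_i))^2$ over density matrices $\sigma'$. Evaluating $H_d$ on the $d$th tensor power of a maximizer gives the lower bound. Since $H_d$ commutes with permutations of the factors, $\lambda_{\max}(H_d)$ is attained by a permutation-invariant density matrix. It then equals $\frac1m\sum_i\tr(\rho_2(X_i\otimes X_i))$, and Theorem~\ref{thm:definetti} gives the upper bound.
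\end{proof}

We do not know the exact value of $\phi$. The measurement at the leaves of our tree uses finite dimension, and strategies with commuting operators on infinite-dimensional spaces are not covered by the proofs above.

\end{document}
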